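\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{\bf Convex boundaries and a dimension-free area bound\\ under positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
X.~Wang conjectured that a compact manifold $M^{n+1}$ with $\Ric\geq n$ and weakly convex boundary satisfies $|\partial M|\leq |S^n|$, with the hemisphere as the model. We prove that $|\partial M|<48\,|S^n|$ in every dimension, with no lower bound on the volume and no assumption on the sectional curvature. This determines the largest possible boundary area up to a factor independent of the dimension. The sharp constant remains open. The proof combines a quasilinear differential inequality for distance functions along the boundary with a Hardy inequality along the geodesic flow.
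\end{abstract}

\section{Introduction}

In this paper we estimate the area of a convex boundary in terms of a lower bound for the Ricci curvature alone. Our estimate gives the spherical boundary area conjecture of Wang \cite{Wang} up to a numerical factor, which is the same in all dimensions.

Let $M^{n+1}$, $n\geq 1$, be a smooth, compact, connected Riemannian manifold with nonempty boundary $\Sigma^n$ and outward unit normal $\nu$. The boundary is called \emph{convex} if its second fundamental form
$$
\II(X,Y)=\langle\nabla_X\nu,Y\rangle
$$
is nonnegative. In particular, a totally geodesic boundary is convex. We write $|\Sigma|$ for its area, $\sigma_n=|S^n|$ for the area of the unit $n$-sphere, and $\omega_n=\sigma_{n-1}/n$ for the volume of the unit ball in $\R^n$.

Hang and Wang \cite{Hang-Wang} proved that $M$ is the hemisphere if $\Ric\geq n$ and $\Sigma$ is convex and isometric to $S^n$. The conjecture in \cite{Wang} drops all assumptions on the intrinsic geometry of $\Sigma$. It asserts that
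\be\label{conjecture}
\Ric\geq n \ \text{ and }\ \II\geq 0\quad\Longrightarrow\quad |\Sigma|\leq |S^n|.
\ee
For $n=1$ this goes back to Toponogov \cite{Toponogov}. If the sectional curvature is at least one, it follows from Petrunin's solution of a problem of Lytchak \cite{Petrunin}. If $n=2$ and $\Sigma$ is a sphere, the eigenvalue estimates of Choi--Wang \cite{Choi-Wang} and Hersch \cite{Hersch} give $|\Sigma|\leq 2|S^2|$. In general dimension, the closest result that we know is due to Bru\`e, Naber and Semola \cite{BNS}. It applies to singular spaces as well, and bounds $|\Sigma|$ by a constant that depends on $n$ and on a positive lower bound for the volume.

There are two difficulties in \eqref{conjecture}. The hypotheses give no lower bound for the Ricci curvature of $\Sigma$, so Bishop's theorem cannot be applied there. Moreover, one has to allow collapse. The intersection of two hemispheres of $S^{n+1}$ has boundary area $|S^n|$ however small its angle is, and it can be approximated by smooth convex domains. Our main result is the following.

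\begin{thm}\label{thm1}
Suppose that $M^{n+1}$ has $\Ric\geq n$ and convex boundary $\Sigma$. Then
$$
|\Sigma|<48\,|S^n|.
$$
\end{thm}

\begin{remark}
We do not prove \eqref{conjecture} with the constant $1$. Theorem \ref{thm1} shows that the supremum of $|\Sigma|/|S^n|$ lies between $1$ and $48$ for every $n$.
\end{remark}

Cutting a closed manifold along a hypersurface, we obtain

\begin{cor}\label{cor1}
In a closed manifold $N^{n+1}$ with $\Ric\geq n$, every closed, connected, embedded, totally geodesic hypersurface has area less than $48\,|S^n|$.
\end{cor}

The same proof has a scale invariant version. It says that, seen from an average point of $M$, the boundary has Euclidean area growth.

\begin{thm}\label{thm2}
Suppose that $M^{n+1}$ has $\Ric\geq 0$ and convex boundary $\Sigma$. Then, for every $T>0$,
$$
\frac 1{\Vol(M)}\int_M |\Sigma\cap B(p,T)|\,dp\leq 75\,\omega_nT^n.
$$
In particular, $|\Sigma|\leq 75\,\omega_n(\operatorname{diam}M)^n$.
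\end{thm}

The product of a large flat torus with a short interval shows that $75$ cannot be replaced in the first inequality by a number smaller than $2$.

Our substitute for a curvature bound on $\Sigma$ is a differential inequality for the distance measured through $M$. Let $p$ be an interior point and let $f$ be the restriction of $d(p,\cdot)$ to $\Sigma$. When $\Ric\geq n$, we show that
\be\label{intro-flux}
\dv_\Sigma\left(\frac{\nabla f}{\sqrt{1-|\nabla f|^2}}\right)\leq\frac{n\cot f}{\sqrt{1-|\nabla f|^2}}
\ee
holds weakly where $f<\frac\pi2$. The operator on the left is the mean curvature operator for spacelike graphs (cf. \cite{Bartnik-Simon}). Bishop's comparison controls the area of $\Sigma$ weighted by the cosine $c=\sqrt{1-|\nabla f|^2}$ of the angle of incidence, and $c$ is small when $M$ is thin. Inequality \eqref{intro-flux} controls the area weighted by $1/c$. The Cauchy--Schwarz inequality then bounds the single layer potential of $\Sigma$ by the square root of the volume potential of $M$, times a factor measuring how soon geodesics from $p$ leave $M$. The integral of the first potential over $M$ equals the integral of the second over $\Sigma$, and this closes the estimate. We use no covering argument, since that would cost a factor exponential in $n$.

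In Section 2 we collect the facts that we need about distance functions. In Section 3 we prove \eqref{intro-flux}. In Section 4 we introduce the two potentials and compare them pointwise. The last section contains two integral inequalities and the proofs of the results above.

We finally mention that \cite{Wang} also contains a flat area conjecture, for $\Ric\geq0$ and $\II\geq 1$, which we do not address. Counterexamples to related conjectures on nonlinear Neumann problems and on Steklov eigenvalues in that setting are given in \cite{Jiang-Sun} and \cite{Girouard-Heliere}.

\section{Distance functions and convex boundaries}

In this section we fix the notation and check that the usual comparison geometry holds up to the boundary. For the rest of the paper, $\Sigma$ is convex and
$$
\Ric\geq nk,\qquad k\in\{0,1\}.
$$
We set $s(t)=t$ if $k=0$ and $s(t)=\sin t$ if $k=1$. We fix a number $T>0$, with $T\leq\frac\pi2$ if $k=1$.

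We regard $M$ as a domain in a closed Riemannian manifold $\tilde M$, with no curvature condition outside $M$. The distance $d$ and the open balls $B(p,t)$ are those of the length metric of $M$. We write $\rho=d(\cdot,\Sigma)$. The first lemma is classical (cf. \cite{Bishop}).

\begin{lemma}\label{transversal}
A geodesic that starts at an interior point is transversal to $\Sigma$ at the first time it meets $\Sigma$. A shortest path in $M$ that starts at an interior point is a geodesic, and it meets $\Sigma$ at most at its other endpoint.
\end{lemma}

\begin{proof}
The function $\rho$ is smooth in a collar of $\Sigma$, and $\nabla^2\rho\leq0$ on $\Sigma$. Hence $\nabla^2\rho\leq C\rho$ in the collar. Along a unit speed geodesic $\gamma$ in the collar, $x=\rho\circ\gamma\geq0$ satisfies $x''\leq Cx$. If $x$ and $x'$ both vanished at the first time of contact, Gronwall's inequality would give $x=0$ slightly earlier, which is absurd.

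A shortest path from an interior point is a geodesic until it meets $\Sigma$, and it arrives transversally. If it continued in $M$ beyond that point, it could be shortened by cutting the corner in a half-space chart.
\end{proof}

Fix an interior point $p$ and write $r=d(p,\cdot)$. For $\xi$ in the unit sphere $S_p\subset T_pM$, let
$$
\tau(p,\xi)\in(0,\infty]
$$
be the first time at which the geodesic $\exp_p(t\xi)$ meets $\Sigma$. Let $\ell(p,\xi)\leq\tau(p,\xi)$ be the last time up to which it is a shortest path in $M$. By Lemma \ref{transversal}, polar coordinates on $\{0<t<\ell(p,\xi)\}$ cover $M$ up to a null set. Write the volume element as $J(t,\xi)\,dt\,d\xi$, where $d\xi$ has total mass $\sigma_n$. Bishop's comparison theorem \cite{Chavel} states that
\be\label{bishop}
t\mapsto\frac{J(t,\xi)}{s(t)^n}\quad\text{is nonincreasing and at most $1$}
\ee
up to the time $\ell(p,\xi)$. As usual, this gives
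\be\label{gromov}
\frac{\Vol B(p,t)}{V_k(t)}\geq\frac{\Vol B(p,R)}{V_k(R)},\qquad 0<t\leq R,
\ee
where $V_k(t)$ is the volume of a ball of radius $t$ in $\R^{n+1}$ for $k=0$ and in $S^{n+1}$ for $k=1$. By approximation, \eqref{gromov} also holds for $p\in\Sigma$. When $k=1$, Myers' argument gives $\operatorname{diam}M\leq\pi$.

Next we study the restriction $f=r|_\Sigma$, using Calabi's support functions \cite{Calabi}.

\begin{lemma}\label{barrier}
The function $f$ is semiconcave on $\Sigma$, and
$$
c:=\sqrt{1-|\nabla f|^2}\geq c_0\quad\text{almost everywhere on $\Sigma$,}
$$
for some $c_0>0$ depending on $p$. Moreover, for $y\in\Sigma$ and $0<\epsilon<r(y)$, there is a smooth function $r_\epsilon$ near $y$ in $\tilde M$ such that $r_\epsilon\geq r$ near $y$ in $M$ and
$$
r_\epsilon(y)=r(y),\qquad|\nabla r_\epsilon|\equiv1,\qquad\partial_\nu r_\epsilon(y)>0,\qquad\Delta r_\epsilon(y)\leq n\,\frac{s'}{s}\big(r(y)-\epsilon\big).
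$$
\end{lemma}

\begin{proof}
The shortest paths from $p$ to the points of $\Sigma$ form a compact family. By Lemma \ref{transversal}, their final velocities have normal component at least some $c_0>0$. If $f$ is differentiable at $y$, the first variation formula shows that the final velocity of any shortest path from $p$ to $y$ is
\be\label{velocity}
\nabla f(y)+c(y)\,\nu.
\ee
This proves the lower bound for $c$.

Now let $y\in\Sigma$ be arbitrary, and let $\gamma$ be a unit speed shortest path from $p$ to $y$. We will use the following consequence of transversality: a curve in $\tilde M$ that is $C^1$-close to a final arc of $\gamma$, and ends in $M$, lies in $M$. Indeed, its signed distance to $\Sigma$ is positive away from the end and strictly decreasing near the end.

Choose a small $\delta>0$, independent of $y$, and let $q=\gamma(r(y)-\delta)$. The function $r(q)+d_{\tilde M}(q,\cdot)$ is smooth near $y$, with a Hessian bound independent of $y$. By the observation above, it touches $f$ from above at $y$. Hence $f$ is semiconcave.

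Small variations of $\gamma$ with fixed endpoints also stay in $M$. Since $\gamma$ minimizes on $[0,r(y)]$, no point $\gamma(t)$ with $\epsilon<t\leq r(y)$ is conjugate to $\gamma(\epsilon)$. Thus $\exp_{\gamma(\epsilon)}$ is invertible near $(r(y)-\epsilon)\gamma'(\epsilon)$, and we may use this local inverse to define
$$
r_\epsilon(z)=\epsilon+|\exp_{\gamma(\epsilon)}^{-1}z|.
$$
For $z\in M$ near $y$, this is the length of a path in $M$ from $p$ to $z$, so $r_\epsilon\geq r$. The remaining properties follow from the Gauss lemma and the Riccati comparison along $\gamma$.
\end{proof}

We end this section with a change of variables. Let
$$
E_p=\{\xi\in S_p:\ \tau(p,\xi)=\ell(p,\xi)\}.
$$
The map $\xi\mapsto\exp_p(\tau(p,\xi)\xi)$ is smooth on the open set $\{\tau<\infty\}$. On $E_p$, its Jacobian is $J(\tau,\xi)$ divided by the normal component of the final velocity. It maps $E_p$ onto $\Sigma$, and by \eqref{velocity} almost every point of $\Sigma$ has exactly one preimage in $E_p$. The area formula therefore gives
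\be\label{area-formula}
\int_\Sigma\phi(r)\,c\,dA=\int_{E_p}\phi(\tau)\,J(\tau,\xi)\,d\xi
\ee
for every Borel function $\phi\geq0$.

\section{A quasilinear inequality on the boundary}

In this section we obtain the counterpart of \eqref{area-formula} for the weight $1/c$. The Laplacian of $f$ on $\Sigma$ involves the term $\nabla^2r(\nu,\nu)$, which is not controlled by the Ricci curvature. The operator in \eqref{intro-flux} is chosen so that this term cancels. We write it as
$$
\mathcal Lf=\dv_\Sigma\left(\frac{\nabla f}{c}\right)=\frac{\Delta_\Sigma f}{c}+\frac{\nabla_\Sigma^2f(\nabla f,\nabla f)}{c^3},\qquad c=\sqrt{1-|\nabla f|^2}.
$$
It is elliptic where $|\nabla f|<1$.

\begin{lemma}\label{identity}
Let $h$ be a smooth function near a point of $\Sigma$ in $\tilde M$, with $|\nabla h|\equiv1$ and $c=\partial_\nu h>0$. Let $Y$ be the tangential part of $\nabla h$ along $\Sigma$. Then
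$$
\mathcal L(h|_\Sigma)=\frac{\Delta h}{c}-\operatorname{tr}\II-\frac{\II(Y,Y)}{c^2}.
$$
\end{lemma}

\begin{proof}
We take the tangential divergence of $\nabla h/c=Y/c+\nu$ and get
$$
\frac{\Delta h-\nabla^2h(\nu,\nu)}{c}-\frac{Y(c)}{c^2}=\mathcal L(h|_\Sigma)+\operatorname{tr}\II.
$$
Since $\nabla^2h(\nabla h,\cdot)=0$, we have
$$
Y(c)=\nabla^2h(Y,\nu)+\II(Y,Y)=-c\,\nabla^2h(\nu,\nu)+\II(Y,Y).
$$
The two terms containing $\nabla^2h(\nu,\nu)$ cancel, and the formula follows.
\end{proof}

\begin{prop}\label{weak-flux}
Let $p$ be an interior point, and let $r$, $f$, $c$ be as in Section 2. If $\zeta\geq0$ is a Lipschitz function on $\Sigma$ that vanishes where $r\geq T$, then
\be\label{weak}
-\int_\Sigma\frac{\langle\nabla\zeta,\nabla f\rangle}{c}\,dA\leq n\int_{\Sigma\cap B(p,T)}\frac{s'(r)}{s(r)}\,\frac\zeta c\,dA.
\ee
\end{prop}

\begin{proof}
By Lemma \ref{barrier} and Alexandrov's theorem, $f$ has a second order Taylor expansion at almost every $y\in\Sigma$. We use this expansion to define $\mathcal Lf(y)$. At such a point, with $r(y)<T$, the functions $f$ and $r_\epsilon|_\Sigma$ have the same gradient, and $\nabla^2_\Sigma f\leq\nabla^2_\Sigma r_\epsilon$. Ellipticity, Lemma \ref{identity} and $\II\geq0$ give $\mathcal Lf(y)\leq\Delta r_\epsilon(y)/c(y)$. Letting $\epsilon\to0$, we obtain
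\be\label{pointwise-flux}
\mathcal Lf\leq\frac{n\,s'(r)}{c\,s(r)}\quad\text{almost everywhere on }\Sigma\cap B(p,T).
\ee

By a partition of unity, we may assume that $\zeta$ is supported in a coordinate chart. Let $f_j$ be mollifications of $f$ in this chart. On the support of $\zeta$, for large $j$, the norms $|\nabla f_j|$ stay below a constant smaller than one, and the Hessians of $f_j$ are uniformly bounded from above. Hence $\mathcal Lf_j$ is uniformly bounded from above. Moreover, $\nabla f_j\to\nabla f$ and $\mathcal Lf_j\to\mathcal Lf$ almost everywhere (see \cite[Chapter 6]{Evans-Gariepy}). By dominated convergence, integration by parts and Fatou's lemma,
$$
-\int_\Sigma\frac{\langle\nabla\zeta,\nabla f\rangle}{c}\,dA=\lim_{j\to\infty}\int_\Sigma\zeta\,\mathcal Lf_j\,dA\leq\int_\Sigma\zeta\,\mathcal Lf\,dA.
$$
Together with \eqref{pointwise-flux}, this proves \eqref{weak}.
\end{proof}

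We now define the mean reciprocal exit time
$$
\Phi(p)=\frac1{\sigma_n}\int_{S_p}\frac{d\xi}{\tau(p,\xi)},
$$
with the convention $1/\infty=0$, and the constant
$$
G_0=T+s(T).
$$

\begin{cor}\label{flux}
For every interior point $p$,
$$
\int_{\Sigma\cap B(p,T)}\frac{1+s'(r)}{c\,s(r)^n}\,dA\leq n\,\sigma_nG_0\,\Phi(p).
$$
\end{cor}

\begin{proof}
Let $G(t)=G_0-t-s(t)$ for $t\leq T$ and $G(t)=0$ for $t\geq T$. Then $G\geq0$. Since $r\geq\rho(p)>0$ on $\Sigma$, we may take $\zeta=G(r)/s(r)^n$ in \eqref{weak}. In the rest of this proof the functions $s$, $s'$, $G$ are evaluated at $r$, and the area integrals are taken over $\Sigma\cap B(p,T)$. Using $|\nabla f|^2=1-c^2$, we find
$$
\int\left(1+s'+nG\frac{s'}s\right)\frac{1-c^2}{c\,s^n}\,dA\leq\int nG\frac{s'}s\,\frac{dA}{c\,s^n},
$$
that is,
\be\label{flux-step}
\int\frac{1+s'}{c\,s^n}\,dA\leq\int\left(1+s'+nG\frac{s'}s\right)\frac c{s^n}\,dA.
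\ee
For $0<r<T$ we have $s'\leq s/r$. Hence
$$
nG\frac{s'}s\leq\frac{nG}r=\frac{nG_0}r-n\left(1+\frac sr\right)\leq\frac{nG_0}r-(1+s').
$$
By \eqref{area-formula} and \eqref{bishop}, the right hand side of \eqref{flux-step} is therefore at most
$$
nG_0\int\frac c{r\,s^n}\,dA\leq nG_0\int_{E_p}\frac{d\xi}{\tau(p,\xi)}\leq n\,\sigma_nG_0\,\Phi(p).\qedhere
$$
\end{proof}

\section{Volume and single layer potentials}

Now we introduce the two functions on which the argument is based. Consider the nonincreasing kernel
$$
K(t)=\begin{cases}s(t)^{1-n},&0<t<T,\\ 0,&t\geq T,\end{cases}
$$
and the potentials
$$
u(p)=\frac1{\sigma_n}\int_MK(d(p,z))\,dz,\qquad U(p)=\frac1{\sigma_n}\int_\Sigma K(d(p,y))\,dA(y).
$$
By Tonelli's theorem,
\be\label{symmetry}
\int_MU\,dp=\int_\Sigma u\,dA.
\ee
We also set
$$
\Theta(t)=\int_0^ts(t')\,dt',\qquad L=\frac{\sigma_{n-1}}{\sigma_n}\,s(T).
$$
Thus $\Theta(t)=t^2/2$ if $k=0$ and $\Theta(t)=1-\cos t$ if $k=1$. In both cases
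\be\label{trig}
s^2=(1+s')\,\Theta.
\ee

\begin{lemma}\label{potential}
The function $u$ is $L$-Lipschitz on $M$. For all $p\in M$ and $R\geq T$,
\be\label{u-bounds}
\Theta(T)\,\frac{\Vol B(p,R)}{V_k(R)}\leq u(p)\leq\Theta(T).
\ee
\end{lemma}

\begin{proof}
Since $K$ is nonincreasing, $u(p)$ is a positive superposition of the volumes of the balls $B(p,t)$ with $t\leq T$. In the model space, the same superposition equals $\int_0^TKs^n\,dt=\Theta(T)$. So \eqref{u-bounds} follows from \eqref{gromov} and from $\Vol B(p,t)\leq V_k(t)$.

Let $\chi$ be a smooth nonincreasing function with compact support in $[0,T)$ and $0\leq\chi\leq K$. The function
$$
F(p)=\int_M\chi(d(p,z))\,dz
$$
is Lipschitz on $M$. Let $p$ be an interior point and $e\in S_p$. For almost every $z$ we have $z=\exp_p(t\xi)$ with $t<\ell(p,\xi)$, and then $d(\cdot,z)$ is differentiable at $p$ with gradient $-\xi$. By dominated convergence and \eqref{bishop},
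$$
\partial_eF(p)=\int_{S_p}\int_0^{\ell(p,\xi)}(-\chi'(t))\,\langle e,\xi\rangle\,J\,dt\,d\xi\leq\int_{S_p}\langle e,\xi\rangle_+\,d\xi\,\int_0^T(-\chi')\,s^n\,dt.
$$
The first factor on the right equals $\omega_n$. Since $s'\geq0$ on $[0,T]$, the second is
$$
n\int_0^T\chi\,s^{n-1}s'\,dt\leq n\,s(T).
$$
Shortest paths between interior points stay in the interior, so $F$ is Lipschitz on $M$ with constant $n\omega_ns(T)=\sigma_nL$. We conclude by letting $\chi$ increase to $K$.
\end{proof}

The results of Sections 2 and 3 combine into the following pointwise estimate.

\begin{prop}\label{pointwise}
For every interior point $p$,
$$
U(p)^2\leq n\,G_0\,u(p)\,\Phi(p).
$$
\end{prop}

\begin{proof}
By \eqref{trig} and the Cauchy--Schwarz inequality,
\be\label{cauchy}
\sigma_n^2\,U(p)^2\leq\int_{\Sigma\cap B(p,T)}\frac{\Theta(r)\,c}{s(r)^n}\,dA\ \int_{\Sigma\cap B(p,T)}\frac{1+s'(r)}{c\,s(r)^n}\,dA.
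\ee
If $\xi\in E_p$ and $\tau=\tau(p,\xi)<T$, the monotonicity in \eqref{bishop} gives
$$
\Theta(\tau)\,\frac{J(\tau,\xi)}{s(\tau)^n}\leq\int_0^\tau s(t)\,\frac{J(t,\xi)}{s(t)^n}\,dt=\int_0^{\ell(p,\xi)}K(t)\,J(t,\xi)\,dt.
$$
Hence, by \eqref{area-formula}, the first integral in \eqref{cauchy} is at most $\sigma_nu(p)$. The second is bounded in Corollary \ref{flux}.
\end{proof}

\section{The area estimates}

In this section we integrate Proposition \ref{pointwise} over $M$. Near the boundary $\Phi$ behaves like $1/\rho$, so we write
$$
u\,\Phi=(\rho\,\Phi)\cdot\frac u\rho.
$$
The first part of the section estimates these two factors, and the second contains the proofs of the theorems. We use the notation
\be\label{def-a}
V=\Vol(M),\qquad a=\frac1V\int_\Sigma u\,dA=\frac1V\int_MU\,dp,
\ee
where the last equality is \eqref{symmetry}. By \eqref{u-bounds}, we have $0<a<\infty$.

\subsection{Two integral inequalities}

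The first lemma is a one-sided form of the mean distance Hardy inequality of Davies \cite{Davies}, applied to the function $\rho$. The method of integrating a one-dimensional inequality by means of Santal\'o's formula is that of \cite{Croke-Derdzinski} and \cite{PRS}. We include the proof in order to record the constant.

\begin{lemma}\label{hardy}
We have
$$
\frac1V\int_M(\rho\,\Phi)^2\,dp\leq\frac2{n+1}.
$$
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of pairs $(p,\xi)$ with $p$ interior, $\xi\in S_p$ and $\tau(p,-\xi)<\infty$. By Lemma \ref{transversal}, each of them is uniquely of the form $(\gamma(t),\gamma'(t))$ with $0<t<\lambda$. Here $\gamma$ is the geodesic leaving a point $y\in\Sigma$ in a strictly inward unit direction $\eta$, and $\lambda=\lambda(y,\eta)\in(0,\infty]$ is its first return time to $\Sigma$. In these coordinates $\tau(p,-\xi)=t$, and Santal\'o's formula \cite{Chavel} reads
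$$
dp\,d\xi=|\langle\eta,\nu\rangle|\,dt\,d\eta\,dA(y).
$$
The function $x=\rho\circ\gamma$ is Lipschitz, and $0\leq x(t)\leq\int_0^t(x')_+$. The classical Hardy inequality gives
$$
\int_0^\lambda\frac{x(t)^2}{t^2}\,dt\leq4\int_0^\lambda(x'(t))_+^2\,dt.
$$
For almost every $(p,\xi)\in\Omega$ the function $\rho$ is differentiable at $p$, and then $x'(t)=\langle\nabla\rho,\xi\rangle$. Integrating in $(y,\eta)$, we obtain
$$
\int_\Omega\frac{\rho(p)^2}{\tau(p,-\xi)^2}\,dp\,d\xi\leq4\int_M\int_{S_p}\langle\nabla\rho,\xi\rangle_+^2\,d\xi\,dp=\frac{2\,\sigma_nV}{n+1}.
$$
By the Cauchy--Schwarz inequality in $\xi$, the left hand side is at least $\sigma_n\int_M(\rho\,\Phi)^2\,dp$.
\end{proof}

The function $u/\rho$ is not integrable, but it satisfies a weak type bound in terms of the boundary values of $u$. We will use it in the following form.

\begin{lemma}\label{weak-type}
We have
$$
\frac1V\int_M\left(\frac u\rho\right)^{2/3}dp\leq3\left(a+\frac L4\right)^{2/3}.
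$$
\end{lemma}

\begin{proof}
Almost every $p\in M$ has a unique nearest point $y(p)$ on $\Sigma$. By Lemma \ref{potential},
$$
\frac{u(p)}{\rho(p)}\leq w(p)+L,\qquad\text{where}\quad w(p)=\frac{u(y(p))}{\rho(p)}.
$$
Since $\Ric\geq0$ and $\operatorname{tr}\II\geq0$, the Heintze--Karcher comparison theorem \cite{Heintze-Karcher} shows that the map $(y,t)\mapsto\exp_y(-t\nu)$ has Jacobian at most $1$ up to the cut locus of $\Sigma$. In these coordinates, the set $\{w>\mu\}$ is contained in $\{t<u(y)/\mu\}$. Therefore
$$
\Vol\{w>\mu\}\leq\frac1\mu\int_\Sigma u\,dA=\frac{aV}\mu,\qquad\mu>0.
$$
It follows that the decreasing rearrangement of $w$, with respect to the probability measure $dp/V$, is at most $a/x$ at each $x\in(0,1)$. Substituting $x=t^3$ and using concavity, we get
$$
\frac1V\int_M(w+L)^{2/3}\,dp\leq\int_0^1\left(\frac ax+L\right)^{2/3}dx=3\int_0^1(a+Lt^3)^{2/3}\,dt\leq3\left(a+\frac L4\right)^{2/3}.\qedhere
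$$
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We will need the Wallis integrals
$$
I_j=\int_0^\pi\sin^jt\,dt=\frac{\sigma_{j+1}}{\sigma_j}.
$$
They decrease in $j$ and satisfy $I_jI_{j-1}=2\pi/j$ for $j\geq1$. Consequently
\be\label{wallis}
I_j\leq\sqrt{\frac{2\pi}j},\qquad I_{j+1}=\frac j{j+1}\,I_{j-1}.
\ee

\noindent\emph{Step 1: An upper bound for $a$.}
\vskip 0.1in

By \eqref{def-a}, Proposition \ref{pointwise} and H\"older's inequality with exponents $4$ and $\frac43$,
\begin{align*}
a&\leq\frac{\sqrt{nG_0}}V\int_M(\rho\,\Phi)^{1/2}\left(\frac u\rho\right)^{1/2}dp\\
&\leq\sqrt{nG_0}\left(\frac1V\int_M(\rho\,\Phi)^2\,dp\right)^{1/4}\left(\frac1V\int_M\left(\frac u\rho\right)^{2/3}dp\right)^{3/4}.
\end{align*}
We square this and apply Lemmas \ref{hardy} and \ref{weak-type}. The result is
$$
a^2\leq b\left(a+\frac L4\right),\qquad\text{where}\quad b=\frac{3\sqrt6\,n\,G_0}{\sqrt{n+1}}.
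$$
If $a>b+\frac L4$, then $a^2>ab+\frac{aL}4>b\left(a+\frac L4\right)$, a contradiction. Hence $a\leq b+\frac L4$, that is,
\be\label{main}
a\leq\frac{3\sqrt6\,n}{\sqrt{n+1}}\,\big(T+s(T)\big)+\frac{s(T)}{4I_{n-1}}.
\ee

\noindent\emph{Step 2: The case $\Ric\geq n$.}
\vskip 0.1in

Take $k=1$ and $T=\frac\pi2$, so that $s(T)=\Theta(T)=1$. For $R>\pi$ we have $B(p,R)=M$ and $V_1(R)=\sigma_{n+1}$. Thus \eqref{u-bounds} gives $u\geq V/\sigma_{n+1}$ on $M$, and so
$$
a\geq\frac{|\Sigma|}{\sigma_{n+1}}.
$$
Note that the volume of $M$ has cancelled. By \eqref{main} and \eqref{wallis},
$$
\frac{|\Sigma|}{\sigma_n}\leq a\,I_n\leq3\sqrt6\,\sqrt{2\pi}\left(\frac\pi2+1\right)+\frac14<47.7.
$$
This proves Theorem \ref{thm1}.

\vskip 0.1in
\noindent\emph{Step 3: The case $\Ric\geq0$.}
\vskip 0.1in

Take $k=0$ and any $T>0$. Now $\Theta(T)=T^2/2$ and $V_0(T)=\sigma_nT^{n+1}/(n+1)$. Tonelli's theorem and \eqref{u-bounds} with $R=T$ give
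$$
\frac1V\int_M|\Sigma\cap B(p,T)|\,dp=\frac1V\int_\Sigma\Vol B(y,T)\,dA(y)\leq\frac{2\sigma_n}{n+1}\,T^{n-1}a.
$$
Since $\sigma_n=n\omega_nI_{n-1}$, we have $\sigma_n/(n+1)=\omega_nI_{n+1}$. By \eqref{main} and \eqref{wallis}, the right hand side is at most
$$
2\,\omega_nT^nI_{n+1}\left(\frac{6\sqrt6\,n}{\sqrt{n+1}}+\frac1{4I_{n-1}}\right)\leq\left(12\sqrt6\,\sqrt{2\pi}+\frac12\right)\omega_nT^n<75\,\omega_nT^n.
$$
Letting $T$ decrease to $\operatorname{diam}M$ gives the last assertion of Theorem \ref{thm2}. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
We may assume that $N$ is connected. Cut $N$ along the given hypersurface $S$. The resulting compact manifold has at most two components. Its boundary is totally geodesic and has total area $2|S|$. Applying Theorem \ref{thm1} to each component, we get $2|S|<2\cdot48\,|S^n|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bartnik-Simon}
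R.~Bartnik and L.~Simon. Spacelike hypersurfaces with prescribed boundary values and mean curvature. \emph{Comm. Math. Phys.}, 87:131--152, 1982.

\bibitem{Bishop}
R.~L. Bishop. Infinitesimal convexity implies local convexity. \emph{Indiana Univ. Math. J.}, 24:169--172, 1974.

\bibitem{BNS}
E.~Bru\`e, A.~Naber, and D.~Semola. Boundary regularity and stability for spaces with Ricci bounded below. \emph{Invent. Math.}, 228:777--891, 2022.

\bibitem{Calabi}
E.~Calabi. An extension of E.~Hopf's maximum principle with an application to Riemannian geometry. \emph{Duke Math. J.}, 25:45--56, 1958.

\bibitem{Chavel}
I.~Chavel. \emph{Riemannian Geometry: A Modern Introduction}. Cambridge University Press, second edition, 2006.

\bibitem{Choi-Wang}
H.~I. Choi and A.-N. Wang. A first eigenvalue estimate for minimal hypersurfaces. \emph{J. Differential Geom.}, 18:559--562, 1983.

\bibitem{Croke-Derdzinski}
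C.~B. Croke and A.~Derdzi\'nski. A lower bound for $\lambda_1$ on manifolds with boundary. \emph{Comment. Math. Helv.}, 62:106--121, 1987.

\bibitem{Davies}
E.~B. Davies. Some norm bounds and quadratic form inequalities for Schr\"odinger operators.~II. \emph{J. Operator Theory}, 12:177--196, 1984.

\bibitem{Evans-Gariepy}
L.~C. Evans and R.~F. Gariepy. \emph{Measure Theory and Fine Properties of Functions}. CRC Press, 1992.

\bibitem{Girouard-Heliere}
A.~Girouard and T.~H\'eli\`ere. An elementary counterexample to Escobar's Steklov conjecture on the three-ball. arXiv:2608.25214, 2026.

\bibitem{Hang-Wang}
F.~Hang and X.~Wang. Rigidity theorems for compact manifolds with boundary and positive Ricci curvature. \emph{J. Geom. Anal.}, 19:628--642, 2009.

\bibitem{Heintze-Karcher}
E.~Heintze and H.~Karcher. A general comparison theorem with applications to volume estimates for submanifolds. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 11:451--470, 1978.

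\bibitem{Hersch}
J.~Hersch. Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes. \emph{C. R. Acad. Sci. Paris S\'er. A-B}, 270:A1645--A1648, 1970.

\bibitem{Jiang-Sun}
R.~Jiang and L.~Sun. Counterexamples to Wang's conjecture. arXiv:2609.13079, 2026.

\bibitem{Petrunin}
A.~Petrunin. Semiconcave functions in Alexandrov's geometry. In \emph{Surveys in Differential Geometry}, vol.~XI, pages 137--201. International Press, 2007.

\bibitem{PRS}
D.~Prandi, L.~Rizzi, and M.~Seri. A sub-Riemannian Santal\'o formula with applications to isoperimetric inequalities and first Dirichlet eigenvalue of hypoelliptic operators. \emph{J. Differential Geom.}, 111:339--379, 2019.

\bibitem{Toponogov}
V.~A. Toponogov. Evaluation of the length of a closed geodesic on a convex surface. \emph{Dokl. Akad. Nauk SSSR}, 124:282--284, 1959.

\bibitem{Wang}
X.~Wang. On compact Riemannian manifolds with convex boundary and Ricci curvature bounded from below. \emph{J. Geom. Anal.}, 31:3988--4003, 2021.

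\end{thebibliography}

\end{document}
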